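\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Hf}{\mathsf{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\mm}{\mu_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem*{THM}{Main Theorem}
\newtheoremstyle{notitle}{10pt}{10pt}{\itshape}{}{\bfseries}{}{ }{\thmnumber{(#2)}}
\theoremstyle{notitle}
\newtheorem{Statement}[equation]{}

\title[Entire curves in $\P^n\setminus H$ in degree $n+o(n)$]
{Algebraic degeneracy of entire curves in complements of generic projective hypersurfaces of asymptotically optimal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

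\begin{document}
\maketitle

\section*{Introduction}

The logarithmic Green--Griffiths--Lang conjecture predicts that the entire curves avoiding a smooth hypersurface of $\P^n$ of degree $d\geq n+2$ lie in a proper subvariety. We prove this for generic hypersurfaces in a range of degrees that begins at $n+o(n)$. Throughout, \emph{generic} refers to a nonempty Zariski open set of equations.

\begin{THM}
There are absolute constants $c>0$ and $C\geq3$ with the following property. If $n\geq2$ and $H\subset\P^n$ is a generic hypersurface of degree
\[
 d\;\geq\; n+C\,n^{1-c},
\]
then a closed algebraic subset $Z\subset\P^n$, of codimension at least $d-n-1$, contains the image of every nonconstant entire curve $f\colon\C\to\P^n\setminus H$.
\end{THM}

In particular $Z$ has codimension at least two, and there is no such curve if moreover $d\geq 2n+1$. Both the codimension and the leading term of the degree bound are optimal: for $n+1\leq d\leq2n$, the lines that meet $H$ in only two points sweep out a subvariety of codimension $d-n-1$.

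\medskip
Darondeau \cite{Dar} obtained codimension two for $d\geq(5n)^2n^n$, following the strategy of Siu \cite{Siu} and of Diverio, Merker and Rousseau \cite{DMR}. The bound was lowered by Merker and Ta \cite{MT}. Brotbek and Deng \cite{BD} proved hyperbolicity of the complement in an explicit high degree. For the hypersurfaces themselves, polynomial bounds are due to B\'erczi and Kirwan \cite{BK} and to Cadorel \cite{Cad}.

The closest work is that of Guo, Hou and Xie. They settle the case $n=2$ in \cite{GHX2}. In \cite{GHX1} they show, for large $n$, that the complement of \emph{almost every} hypersurface of degree $d\geq2n+1$ is Kobayashi hyperbolic, and they ask whether a set of full measure can be replaced by a Zariski open set. As far as entire curves in the complement are concerned, our theorem does this, and it also covers most degrees below $2n+1$.

We do not reach the conjectural bound $n+2$, nor all smooth hypersurfaces. Our jets have order roughly $n^{O(n/(d-n))}$ at best, and this order has to stay below the number of coefficients of the equation. The exponent $c$ is effective but small, and we do not compute it.

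\medskip
As in Siu's method, a jet differential is differentiated in directions that move the equation of $H$. Global slanted vector fields are replaced by a bound for the Harder--Narasimhan slopes of the tangent bundle of the jet space, along one generic entire curve. To obtain this bound we view $H$ as a linear section of a hypersurface with more variables. The new coefficients are generic \emph{independently of the curve}, so they may be specialized at will.

Several ideas are borrowed. That the cost of a variation can be shared among the very many coefficients of the equation is central, in an analytic form, in \cite{GHX1}. The use of slopes with an auxiliary polynomial follows Faltings and W\"ustholz \cite{FW}. Our heights combine McQuillan's tautological inequality \cite{McQ} with the ultraproducts of Ben Yaacov and Hrushovski \cite{BH}. Riedl and Yang \cite{RY} enlarge the ambient space for a different purpose.

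\medskip
Section~1 constructs the generic entire curve and deduces the theorem from three statements about it. Section~2 produces jet differentials of low multiplicity at a prescribed point. Section~3 contains the slope estimates, which give the second of the three statements. The other two are proved in the appendices.

\section{Algebraic degeneracy of entire curves}

\subsection{Reduction to large dimension}
Let $c>0$ be small, let $n\geq n_0(c)$ be large, and put $\nu=n^c$. It is enough to treat the degrees
\begin{equation}\label{range}
 n+n/\nu\;\leq\; d\;\leq\;2n+2 .
\end{equation}
Indeed, with $C=2n_0+3$, in every other case of the theorem the integer $n'=\lfloor(d-1)/2\rfloor$ is at least $\max(n,n_0)$. The complement of a generic hypersurface of degree $d$ in $\P^{n'}$ then contains no entire curve, and a generic $H\subset\P^n$ is a linear section of such a hypersurface.

We assume \eqref{range} from now on. The constants implied by $O(1)$ are absolute. An absolute constant $C_1$ is fixed in Appendix~B, and $c$ is chosen after it, so that every $\nu^{O(1)}$ below is at most $n^{1/10}$. We write $S_j$ for the space of forms of degree $j$ in $n+1$ variables, and we set
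\[
 s=\lceil\nu^{C_1+9}\rceil .
\]

\subsection{The generic entire curve}
Consider the pairs $(F,y)\in S_d\times\P^n$ such that $y$ lies on a nonconstant entire curve avoiding $\{F=0\}$. Take the closure of this set in the Zariski topology over $\Qbar$, and let $\mathcal Y$ be an irreducible component that dominates $S_d$. We have to show that the generic fibre of $\mathcal Y\to S_d$ has dimension at most $2n+1-d$.

Choose equations $F_p$ and nonconstant entire curves $f_p$ avoiding $\{F_p=0\}$, such that the points $(F_p,f_p(0))$ lie in $\mathcal Y$ and eventually leave each proper $\Qbar$-subvariety of it. After composing with $e^\zeta-1$, we have $\log r=o(T(r,f_p))$. Lift $f_p$ to $x_p\colon\C\to\C^{n+1}$ with $F_p(x_p)=1$.

Fix a nonprincipal ultrafilter on the indices $p$. In the ultrapower of the field of algebroid functions, with derivation $D=d/d\zeta$, our sequences define a form $F$ with constant coefficients and a vector $x$ with $F(x)=1$. The coefficients of $F$ are algebraically independent over $\Q$. Let $\kk$ be the algebraic closure of the field of constants of $\Q(F,x,Dx,\dots)$, and put
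\[
 K=\kk(x,Dx,D^2x,\dots).
\]
This is a countable differential field, with field of constants $\kk$. A point $y$ with coordinates in $K$ has the Taylor series $y(t)=\sum D^ly\,t^l/l!$, whose class modulo $t^{k+1}$ is its \emph{$k$-jet}.

\subsubsection*{Heights}
A point $y\in\P^M(\overline K)$ is represented by algebroid curves $y_p$. Its \emph{height} is the limit along the ultrafilter
\[
 h(y)=\lim\frac{T(r_p,y_p)}{T(r_p,f_p)} .
\]
Proximity, counting and ramification terms are normalized in the same way.

The radii $r_p$ are chosen as follows. Since $\overline K$ is countable, there are countably many instances over $\overline K$ of the first main theorem and of the lemma on the logarithmic derivative \cite{NW}. For fixed $p$, each has an error term $o(T(r,f_p))$ outside a set of radii of finite measure. We take $r_p$ such that the first $p$ errors are at most $T(r_p,f_p)/p$. All error terms then vanish in the limit.

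We have $h(x)=1$. The height of a polynomial is that of its coefficients, and $h(PQ)=h(P)+h(Q)$. The height of a linear subspace is that of its Pl\"ucker coordinates.

\subsubsection*{Models}
A \emph{model} is a smooth projective $\kk$-variety $Y$ with $\kk(Y)\subset K$. It specializes, for almost all $p$, to a complex variety with an entire curve. The limit of the normalized characteristic functions is a linear form $\alpha$ on line bundles. By the first main theorem it is nonnegative on effective divisors, so it is a movable class. A \emph{place} of $Y$ is a prime divisor $E$ with $\alpha\cdot E>0$.

A model is \emph{adapted} to finitely many points, subspaces or jets if these define morphisms from $Y$ to projective spaces, Grassmannians or projective compactifications of jet bundles.

\begin{Statement}\label{taut}
On a model adapted to $y\in\P^M(K)$, one has $h(y)=\alpha\cdot y^*\O(1)$. If $y$ is only a rational map on $Y$, then $h(y)\leq\alpha\cdot y^*\O(1)$.

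On an adapted model, the $k$-jet of a $K$-point of a smooth projective variety has no pole at any place. At a place, the vectors $Dx,\dots,D^kx$ have order at least that of $x$.
\end{Statement}

\begin{proof}
The first part is the functoriality of characteristic functions. For the second, the polar divisor has counting function zero, because the curves and the lifts $x_p$ are holomorphic and $x_p$ has no zero. Its proximity function is zero by the lemma on the logarithmic derivative.
\end{proof}

\subsection{Proof of the main result}
Let $Z_0\subset\P^n$ be the Zariski closure of $[x]$ over $\kk$, and let $\Hf$ be its Hilbert function. Write $H=\{F=0\}$. The next three statements are proved in Appendix~A, Section~3 and Appendix~B respectively.

\begin{Statement}\label{stA}
If $\dim Z_0\geq2$, then $\Hf(s)\geq2^s$.
\end{Statement}

\begin{Statement}\label{stB}
Suppose that $\Hf(s)\geq2^s$. Then there exist over $K$ a geometrically irreducible plane curve $\{g=0\}$ of degree $e\leq300\nu$, a smooth point $w$ on it, and forms $\Psi=(\Psi_0,\dots,\Psi_n)$ of degree $e$, such that
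\[
 [x]=[\Psi(w)],\qquad h(w)\leq1,\qquad d\cdot\max\bigl(h(g),h(\Psi)\bigr)\leq\nu^{-C_1}.
\]
\end{Statement}

\begin{Statement}\label{stC}
In this situation, the closure $\Gamma$ of $\Psi(\{g=0\})$ is a curve that meets $H$ in at most $\nu^9$ points. If $\Gamma$ is a line, it meets $H$ in at most two points.
\end{Statement}

Let $\tau$ be the transcendence degree of $[x]$ over $\Q(F)$. Evaluation at $\zeta=0$ shows that the generic fibre of $\mathcal Y\to S_d$ has dimension at most $\tau$. It remains to prove that $\tau\leq2n+1-d$.

\subsubsection*{Algebraic curves}
Suppose that $\dim Z_0=1$. For almost all $p$, the curve $f_p$ lies in a specialization of $Z_0$. Hence the normalization of $Z_0\setminus H$ is $\mathbb A^1$ or $\mathbb G_m$. The closure of $[x]$ over $\overline{\Q(F)}$ has dimension $\tau$ and is covered by such curves, so it is not of log general type.

Pacienza and Rousseau \cite{PR} proved that, for very general $H$, every subvariety of $\P^n\setminus H$ of dimension greater than $2n+1-d$ is of log general type. This applies to our $F$, whose coefficients are algebraically independent. Thus $\tau\leq2n+1-d$.

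\subsubsection*{Moving curves}
If $\dim Z_0\geq2$, the three statements give a curve $\Gamma$ through $[x]$, of degree $e'\leq e^2$. We count the parameters of $(\Gamma,F,[x])$.

If $e'=1$, the line depends on $2n-2$ parameters. The restriction $F|_\Gamma$ depends on at most $3$ parameters instead of $d+1$, and the point on one more. Hence $\tau\leq2n+1-d$.

If $e'\geq2$, the curve spans at most a $\P^{e'}$, in which it is determined up to finitely many choices by $e'$ plane projections. It therefore depends on at most $(e'+1)n+\nu^{O(1)}$ parameters. A general plane projection shows that $S_d|_\Gamma$ has dimension at least $de'-e'^2$. On the other hand, $F|_\Gamma$ is determined up to a scalar by its divisor on the normalization, which is supported on $\nu^{O(1)}$ points. Hence
\[
 \tau\leq n-e'(d-n)+\nu^{O(1)}<2n+1-d .
\]
This proves the Main Theorem.\qed

\section{Existence of jet differentials with low multiplicity}

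\subsection{Statement}
Let $X$ be a smooth projective variety of dimension $N\geq2$, and let $E$ be a vector bundle of rank $N$. A \emph{jet algebra of order $k$ modelled on $E$} is a sheaf of graded $\O_X$-algebras $\mathcal A=\bigoplus\mathcal A_m$ such that:
\begin{itemize}
\item locally, $\mathcal A$ is a polynomial algebra in $N$ variables of each weight $1,\dots,k$;
\item in each of these weights, the quotient by the decomposable elements is $E$.
\end{itemize}
The logarithmic Green--Griffiths jet differentials along a smooth divisor are an example, with $E$ the logarithmic cotangent bundle. A point of $\operatorname{Spec}\mathcal A$ is \emph{regular} if some coordinate of weight one is nonzero there.

\begin{Statement}\label{exist}
There is an absolute constant $C_0$ with the following property. Let $\gamma$ be a regular point over $o\in X$. Let $A$ be a line bundle such that $A$, $A\otimes\mathfrak m_o$ and $E\otimes A^2$ are globally generated. Let $b\geq\max(N,C_0)$, let $\delta\in[1/b,b]$ be rational, and put $\delta'=\min(\delta,1)$. Assume that
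\[
 \bigl(c_1(E\otimes A^2)+c_1(A)\bigr)^N\leq b^N,
 \qquad
 k\geq(N\log b)^{C_0/\delta'}\,b^{C_0/\delta}.
\]
Then there are integers $\lambda\geq1$ and $m\leq Nk\lambda$, and a section
\[
 P\in H^0\bigl(X,\mathcal A_m\otimes(\det E)^{-\lambda}\otimes A^{\delta N\lambda}\bigr),
\]
whose multiplicity at $\gamma$, on $\operatorname{Spec}\mathcal A$, is at most $3N\lambda$.
\end{Statement}

The sections of larger multiplicity form a linear subspace. Hence $P$ can be chosen over a field of definition of $(X,\mathcal A,A)$, even when $\gamma$ is only defined over an extension.

\subsection{Morse inequalities}
Put $L=1+\frac12+\dots+\frac1k$ and $m=Nku$, where $u$ is large and divisible. Let $\lambda$ be a fixed rational multiple of $u$ between $(1-\delta'/20)Lu$ and $(1-\delta'/30)Lu$. Set
\[
 \sigma=\delta'\lambda/2,\qquad B=(\det E)^{-\lambda}\otimes A^{\delta N\lambda},\qquad V=E\otimes A^2 .
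\]
We first bound $h^1=h^1(\mathcal A_m\otimes B\otimes\mathfrak m_o^\sigma)$, working on the blow-up of $o$.

Give $V$ a metric with Griffiths semipositive curvature $\Theta$. Let $\omega$ and $\omega'$ be semipositive forms representing $A$ and $A$ minus the exceptional divisor. The bundle $\mathcal A_m$ has a filtration with graded bundle
\[
 \bigoplus_{l_1+2l_2+\dots+kl_k=m}S^{l_1}E\otimes\dots\otimes S^{l_k}E .
\]
Apply the holomorphic Morse inequalities on the associated weighted projective bundle. Demailly's computation \cite[\S2]{Dem} can be stated as follows. Let $Z_1,\dots,Z_k$ be independent standard Gaussian vectors in $\C^N$, and put
\[
 \mathsf W_0=\sum_j\frac{Z_jZ_j^*}{j},\qquad \Sigma=\sum_j|Z_j|^2,\qquad \mathsf W=\frac m\Sigma\,\mathsf W_0 .
\]
In a unitary frame of $V$, the horizontal part of the curvature is the random form
\[
 \vartheta=\tr\bigl(\Theta\,(\mathsf W-\lambda)\bigr)+\bigl(\delta N\lambda-\sigma-2\tr(\mathsf W-\lambda)\bigr)\omega+\sigma\omega' ,
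\]
and, as $u\to\infty$,
\begin{equation}\label{morse}
 h^1\leq\frac{\rk\mathcal A_m}{N!}\left(\int\mathbb E\bigl[\mathbf 1_{\{\vartheta\text{ has index }1\}}\,|\vartheta^N|\bigr]+o(u^N)\right).
\end{equation}

Consider the three conditions
\[
 \Bigl|\frac\Sigma{Nk}-1\Bigr|\leq\frac{\delta'}{100},\qquad
 \tr\mathsf W_0\leq\Bigl(1+\frac\delta{100}\Bigr)NL,\qquad
 \mathsf W_0\geq\Bigl(1-\frac{\delta'}{100}\Bigr)L .
\]
Together they give $\mathsf W\geq\lambda$ and $2\tr(\mathsf W-\lambda)\leq\delta N\lambda/2$, hence $\vartheta\geq0$. We bound the probability that they fail, with $c'>0$ an absolute constant.
\begin{itemize}
\item The first fails with probability at most $2e^{-c'\delta'^2Nk}$, by Bernstein's inequality.
\item We have $\mathbb E\,e^{\tr\mathsf W_0/2}=\prod_j(1-\frac1{2j})^{-N}\leq e^{N(L/2+1)}$. So the second fails with probability at most $e^{N-\delta NL/200}$.
\item For the third, keep only the terms with $j>J=k^{\delta'/300}$. Each entry of their sum is within $1/N$ of its mean, except with probability $4e^{-c'J/N^2}$. When this holds for all entries, $\mathsf W_0\geq L-\log J-2$, which is enough.
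\end{itemize}
For $C_0$ large, the total probability of failure is at most $b^{-12N}$.

In all cases $|\vartheta^N|\leq M^N(\tr\Theta+\omega+\omega')^N$, where $M=3\tr\mathsf W+(3+\delta)N\lambda$. The integral of $(\tr\Theta+\omega+\omega')^N$ is at most $(2b)^N$. Since $\Sigma$ is independent of $\mathsf W$,
\[
 \|\tr\mathsf W\|_{L^{2N}}\leq u\,\|\tr\mathsf W_0\|_{L^{2N}}\leq3NLu .
\]
By Cauchy--Schwarz, the integral in \eqref{morse} is at most $b^{-6N}\bigl(2b(13+\delta)N\lambda\bigr)^N$, which is at most $(\sigma/b)^N$. For large $u$ we obtain
\begin{equation}\label{h1}
 h^1\leq\tfrac14\dim\bigl(\mathcal A_m\otimes\O_X/\mathfrak m_o^\sigma\bigr).
\end{equation}

\subsection{End of the proof of \eqref{exist}}
Trivialize $\mathcal A$ near $o$. Dehomogenize by a variable of weight one that does not vanish at $\gamma$. The fibre of $\mathcal A_m$ becomes the space of polynomials of weight at most $m$ in the other variables. This space is stable under translation, so we may centre the variables at $\gamma$.

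The mean ordinary degree of its monomials is at most $(1+o(1))NLu$. Therefore the polynomials of multiplicity greater than $2NLu$ at $\gamma$ form a subspace of relative dimension at most $\frac12+o(1)$.

By \eqref{h1}, the global sections of $\mathcal A_m\otimes B$ fill at least three quarters of $\mathcal A_m\otimes\O_X/\mathfrak m_o^\sigma$. Some section thus has a Taylor coefficient at $o$, of order less than $\sigma$, whose multiplicity at $\gamma$ is at most $2NLu$. Its total multiplicity is at most $\sigma+2NLu\leq3N\lambda$.\qed

\section{Slanted directions with small poles}

In this section we assume that $\Hf(s)\geq2^s$, and we prove \eqref{stB}. We fix
\[
 k=\lfloor\exp(\nu^{C_1+8})\rfloor,\qquad \delta=1/\lceil\nu^{C_1+7}\rceil,\qquad j=\lfloor(d-n)/16\rfloor .
\]

\subsection{Slopes}
Let $Y$ be a smooth projective variety with a movable class $\alpha$. A \emph{bundle} will mean a reflexive sheaf on $Y$. Morphisms are only required to be regular at the places, and surjectivity is only tested there. Degrees and slopes are taken with respect to $\alpha$. They do not change when the ground field is enlarged, which we do freely in order to choose generic constants. On a model we write $\O(1)=x^*\O(1)$, which has degree one.

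Let $\mm(\T)$ be the least slope of a quotient of $\T$. A lower bound for $\mm$ passes to extensions and to targets of generically surjective morphisms. Moreover $\mm$ is additive on tensor products \cite{GKP}.

Call a morphism from a bundle to a coherent sheaf \emph{$\eta$-good} if it is surjective and its kernel satisfies $\mm\geq-\eta$.

\begin{Statement}\label{good}
\textup{(a)} Let $\mathcal L_0\supset\mathcal L_1\supset\dots\supset0$ be a finite filtration, and let $\T_i\to\mathcal L_i$ be morphisms such that each $\T_i\to\mathcal L_i/\mathcal L_{i+1}$ is $\eta$-good. Then $\bigoplus\T_i\to\mathcal L_0$ is $\eta$-good.

\textup{(b)} If a composite $\T'\to\T\to\mathcal L$ is $\eta$-good and $\mm(\T)\geq-\eta$, then $\T\to\mathcal L$ is $\eta$-good.

\textup{(c)} In a family of morphisms between two fixed bundles, parametrized by an affine space, the generic member is $\eta$-good as soon as one member is.
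\end{Statement}

\begin{proof}
In (a), the kernel is a successive extension of the given kernels. In (b), it is a quotient of $\T\times_{\mathcal L}\T'$, which is an extension of $\T$ by $\ker(\T'\to\mathcal L)$. In (c), a divisor of positive degree along which the map is not surjective specializes. So does a subsheaf of the dual of the source that contains the dual of the target, and saturation can only increase its degree.
\end{proof}

The following remark takes the place of repeated Lie derivatives.

\begin{Statement}\label{lead}
Let $\gamma$ be a smooth rational point of a variety over the function field of $Y$, and let $P$ be a local section of a line bundle, of multiplicity $\sigma$ at $\gamma$. Suppose that the tangent space and the fibre at $\gamma$ are the generic fibres of bundles $\T$ and $B$. Suppose also that at each place there are formal coordinates, whose differentials form a basis of $\T^*$, in which $P$ has integral coefficients with respect to $B$. If $\mm(\T)\geq-\eta$, then $\deg B\geq-\sigma\eta$.
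\end{Statement}

\begin{proof}
The leading form of $P$ is a nonzero morphism $S^\sigma\T\to B$.
\end{proof}

\subsection{Forms of small height with prescribed contact}
The height of subspaces is submodular. Hence, for a subspace $M\subset K^N$ and $\eta>0$, the function $h(W)-\eta\dim W$ on the subspaces of $M$ has a largest minimizer $M^\eta$. (Take the largest dimension in which the infimum is approached. Two subspaces of that dimension that nearly attain it must coincide, since their sum nearly attains it too.)

The subspace $M^\eta$ is the largest one all of whose quotients have slope at least $-\eta$, and
\begin{equation}\label{HN}
 h(M^\eta)+\eta\,\dim(M/M^\eta)\leq h(M).
\end{equation}
The same holds on a fixed variety $Y$, with $h$ replaced by minus the $\alpha$-degree.

Let $M_i$ be the space of forms $P\in S_s\otimes K$ with $P(x(t))\equiv0$ modulo $t^i$. Here the coefficients of $P$ are \emph{not} expanded in $t$. Put $W_i=M_i^{\,\eta}$ with $\eta=n^{-2}$, and let
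\[
 \mathrm{lc}_i\colon W_i\longrightarrow\O(s)
\]
send $P$ to the coefficient of $t^i$ in $P(x(t))$.

\begin{Statement}\label{contact}
For $0\leq i\leq k$, the morphism $\mathrm{lc}_i$ is nonzero.
\end{Statement}

\begin{proof}
The operator $D-\partial_t$ kills $x(t)$, so $DM_{i+1}\subset M_i$. For a subspace $W$, the linear map $W\to(W+DW)/W$ induced by $D$ is the derivative of a point of a Grassmannian. By \eqref{taut}, it has no pole at the places of an adapted model. It follows that all quotients of $W_{i+1}+DW_{i+1}$ have slope at least $-n^{-2}$, whence $DW_{i+1}\subset W_i$.

Suppose that $\mathrm{lc}_i=0$. Then $W_i=W_{i+1}$ is stable under $D$. It is therefore spanned by forms with coefficients in $\kk$, and these vanish on $Z_0$. But $M_i$ is cut out by $i$ linear forms of height at most $s$. So \eqref{HN} gives $\Hf(s)\leq k+ksn^2<2^s$, a contradiction.
\end{proof}

From now on all models are adapted to the $W_i$ and to the $k$-jet of $x$. In particular $\mm(W_i)\geq-n^{-2}$.

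\subsection{Adding variables}
Let $\Lambda\subset K^{n+1}$ be a subspace containing $x$, of dimension $\rho$ and height at most one. Let $Y$ be a model adapted to the $k$-jet of $\Lambda$.

For $0\leq\theta\leq1$, we work on $Y\times\P^1$ with the movable class $\alpha+\theta[\P^1]$. Lower bounds for $\mm$ are preserved by pullback from $Y$, as one sees by restricting a quotient to the two general fibres. Let $a=(a_0,a_1)$ be the coordinates on $\P^1$.

Take integers $1\leq\kappa\leq d$ and $0\leq d'\leq d$, with $d'=0$ or $\kappa>n+1$. Assume that
\[
 N=\rho(n+1-\rho)+\rho+\kappa\leq n\nu^3 .
\]
Put $\mathcal L=\O(d,d')$. Given forms $G_1,\dots,G_\kappa$ of bidegree $(d-1,d')$ with constant coefficients, define
\begin{align*}
 \varphi_i\colon\ \O(1)^\kappa\oplus(W_i\otimes S_{d-s})&\longrightarrow\mathcal L,\\
 (y,\,P\otimes P')&\longmapsto\sum_l y_l\,G_l(x,a)+a_0^{d'}\,\mathrm{lc}_i(P)\,P'(x).
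\end{align*}

\begin{Statement}\label{main}
If $\varphi_0,\dots,\varphi_k$ are $\eta$-good for some choice of the $G_l$ and some $\eta\geq0$, then
\[
 d-\rho-\kappa\;\leq\; n\,h(\Lambda)+2+3N(\delta+\eta).
\]
\end{Statement}

\begin{proof}
Let $X$ be the variety of triples $(\Lambda,[x:y],a)$, where $\Lambda$ lies in the Grassmannian, $x\in\Lambda$, $y\in\C^\kappa$ and $a\in\P^1$. It is smooth of dimension $N$. Consider on $X$ the divisor $H'$ with equation
\[
 F'=a_0^{d'}F(x)+\sum_l y_l\,G_l(x,y,a),
\]
where now the $G_l$ are generic forms of bidegree $(d-1,d')$ in $(x,y)$ and $a$.

This divisor is smooth off $\{y=0\}$ by Bertini's theorem. It is smooth along $\{y=0\}$, either because $d'=0$ and $H$ is smooth, or because the $G_l$ have no common zero there. By \eqref{good}(c), the maps $\varphi_i$ built from $G_l(x,0,a)$ are still $\eta$-good.

\smallskip\noindent\emph{The jet differential.}
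Let $A$ be the sum of the three hyperplane classes on $X$. Then $\Omega_X(\log H')\otimes A^2$ is globally generated. On an affine chart $\C^N$, the embedding by $A$ is given by polynomials of degree at most $\rho+3$, so $A^N\leq(\rho+3)^N$. Hence \eqref{exist} applies, with $b=n^4$, at the regular jet
\[
 \gamma=\bigl(\Lambda(t),[x(t):0],a\bigr).
\]
We obtain a logarithmic jet differential $P$, of multiplicity at most $3N\lambda$ at $\gamma$, with values in $B=-\lambda(K_X+H')+\delta N\lambda A$. Along $\gamma$,
\[
 \deg(K_X+H')=d-\rho-\kappa-n\,h(\Lambda)+(d'-2)\theta,\qquad\deg A\leq3 .
\]
The coefficients of $(F,G)$ are algebraically independent. So $P$ extends to a neighbourhood of $(F,G)$ in the space of such coefficients.

\smallskip\noindent\emph{The deformations.}
Deform these coefficients together with the jet $(\Lambda,x,y,a)(t)$, taken in homogeneous coordinates for $(x,y)$ and $a$. Impose that the value of $F'$ on the jet remain equal, modulo $t^{k+1}$, to its initial value $a_0^{d'}$.

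By \eqref{taut}, the initial jet is integral at every place once $x$ and $a$ are scaled to be primitive. The differential of our $k+1$ equations is therefore a morphism
\[
 \T\longrightarrow\mathcal L[t]/(t^{k+1}).
\]
The bundle $\T$ is a successive extension of trivial bundles, of copies of the tangent bundle of the Grassmannian, and of copies of $\Lambda(1)$, $\O(1)$ and $\O(0,1)$. Thus $\mm(\T)\geq0$.

The variations $t^iy$ of the new coordinates, and the variations $PP'$ of $F$ with $P\in W_i$, are sent into $t^i\mathcal L[t]$. The coefficient of $t^i$ in their image is given by $\varphi_i$. By \eqref{good}(a) and (b), the differential is $\eta$-good.

At each place, the implicit function theorem now gives integral formal coordinates on the space of deformations. In these coordinates the jet is integral. So are the logarithmic derivatives of a local equation of $H'$, because $F'$ does not depend on $t$ along the deformed jet. Hence $P$ has integral coefficients. Its multiplicity is at most $3N\lambda$, since this already holds with $(F,G)$ fixed. We conclude by \eqref{lead}.
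\end{proof}

\subsection{First application: a moving curve}
Let $w_0,w_1,w_2$ be three linear forms in $n+1$ variables whose coefficients $\ell$ are indeterminates. Write $w$ for their value at $x$, and $R_i$ for the space of forms of degree $i$ in three variables. We substitute $w_0,w_1,w_2$ to map $R_i$ to $S_i$. Put $\eta_0=1/(100\nu)$.

\begin{Statement}\label{factor}
On any model, let $U\neq0$ be a subbundle of $R_j$ whose elements vanish at $w$, with $\mm(U)\geq-\eta_0$. Then the greatest common divisor of the elements of $U$ vanishes at $w$.
\end{Statement}

\begin{proof}
Let $g$ be this common divisor, and suppose that $g(w)\neq0$. Then $U$ contains $gP_1$ and $gP_2$ with $P_1,P_2$ coprime. Let $z$ be a general constant combination of $w_0,w_1,w_2$, and let $\Delta$ be the divisor of $z(x)$.

The ideal $(P_1,P_2,z)$ contains all forms of degree $2j-\deg g$. Hence the saturated subbundle $\mathcal E\subset R_{2j}$ spanned by $U R_j$ and $zR_{2j-1}$ contains
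\[
 P_0=g\,w_0^{\,2j-\deg g}.
\]
This form does not depend on $z$. Since $z$ is general, $P_0$ is integral along $\Delta$, the values $P_0(w)$ and $w_0(x)$ are units there, and every $\mathrm{lc}_i$ is surjective there.

In particular, evaluation $\mathcal E\to\O(2j)|_\Delta$ is surjective. Its kernel is generically generated by $U\otimes R_j$ and $zR_{2j-1}$. It is therefore $\eta_0$-good.

We apply \eqref{main} with $\Lambda=K^{n+1}$, $d'=\theta=0$, $\kappa=4j$ and
\[
 G_l=z^{\,d-l}\,w_0^{\,l-1}\qquad(1\leq l\leq\kappa).
\]
These forms map $\O(1)^\kappa$ onto $z^{d-\kappa}\O(\kappa)\subset\mathcal L$, with kernel $\O^{\kappa-1}$. The quotient is filtered by the powers $z^b$, for $b<d-\kappa$. The $b$-th graded piece receives an $(\eta_0+n^{-2})$-good morphism from
\[
 W_i\otimes\mathcal E\cdot z^b\,w_0^{\,d-s-2j-b}.
\]
By \eqref{good}, all the $\varphi_i$ are $(\eta_0+n^{-2})$-good.

Here $N\leq2n$. The left side of \eqref{main} is at least $n/(2\nu)$, while the right side is at most $n/(10\nu)$. This is a contradiction.
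\end{proof}

Fix a model, and let $M\subset R_j$ be the bundle of forms vanishing at $w$. It has degree $-j$. Apply \eqref{factor} to $U=M^{\eta_0}$, and call $g$ the common divisor.

By \eqref{HN}, $U$ has codimension at most $1+j/\eta_0$ in $R_j$, and $\deg U\geq-j$. The first fact gives $\deg g\leq300\nu$. By Gauss's lemma, the second gives $h(g)\leq j/\rk U\leq4/j$. Clearing denominators in $\ell$, we obtain a nonzero ternary form $\Phi$ with coefficients in $K[\ell]$ such that
\[
 \Phi(w)=0,\qquad e=\deg\Phi\leq300\nu,\qquad h_1=h(\Phi)\leq4/j .
\]
Here $h(\Phi)$ is the height of all the coefficients in $K$.

Choose such a $\Phi$ with $e$ minimal and with no factor in $K[\ell]$. It is irreducible, and a nonzero partial derivative of it, say $\partial_2\Phi$, does not vanish at $w$. Having a smooth rational point, it is geometrically irreducible.

Let $\Psi$ be the gradient of $\Phi$ with respect to the coefficients of $w_2$. Differentiating $\Phi(w)=0$ with respect to these coefficients gives
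\begin{equation}\label{param}
 \Psi(w)+\partial_2\Phi(w)\,x=0 .
\end{equation}
Specializing $\ell$ to a general $\kk$-point yields $g$, $w$ and $\Psi$ as in \eqref{stB}, with $h(g)$ and $h(\Psi)$ at most $h_1$. So far, however, we only know that $dh_1=O(\nu)$.

\subsection{Second application: the curve moves slowly}
Let $\Lambda$ be the span of the coefficient vectors of the specialized $\Psi$. By \eqref{param} it contains $x$, and
\[
 \rho\leq(e+2)^2,\qquad h(\Lambda)\leq\rho h_1 .
\]
Since $\rho$ is small, \eqref{main} now allows almost $d$ new variables. We take
\[
 d'=\lfloor n\nu^{-C_1-3}\rfloor,\qquad\kappa=d-d'>n+1,\qquad\theta=4/d .
\]

\begin{Statement}\label{slow}
One has $jh_1/(3e)<d'\theta$.
\end{Statement}

This gives $dh_1<12ed'/j\leq\nu^{-C_1}$, and so completes the proof of \eqref{stB}.

\begin{proof}
Suppose the contrary. Work on a model adapted to $\Phi$ and to the $k$-jet of $\Lambda$, with $\ell$ indeterminate again.

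The subbundle $U=\Phi R_{j-e}$ of $R_j$ is a sum of line bundles of degree $-h_1$. Hence $R_j/U$ has slope at least $jh_1/(3e)$. Let $\mathcal E/U$ be its maximal destabilizing subbundle, so that
\[
 \mm(\mathcal E/U)\geq d'\theta,\qquad\mm(\mathcal E)\geq-h_1\geq-\eta_0 .
\]
The elements of $\mathcal E$ have no common factor, because $\Phi$ is irreducible. By \eqref{factor}, evaluation at $w$ is a nonzero morphism $\mathcal E/U\to\O(j)$.

On $Y\times\P^1$, put $z=a_0w_1-a_1w_0$, and let $\Delta$ be the divisor of $z(x)$. It is irreducible of degree $1+\theta$, and it dominates both factors. Thus $a_0$ is a unit along $\Delta$, and the maps $\mathrm{lc}_i$ and $\mathcal E/U\to\O(j)$ are surjective there. Take
\[
 G_l=z^{d'}w_0^{\,\kappa-l}w_1^{\,l-1}\qquad(1\leq l\leq\kappa).
\]
These forms map $\O(1)^\kappa$ onto $\mathcal L(-d'\Delta)$, with kernel $\O^{\kappa-1}$.

Let $\mathcal R$ be the trivial bundle of forms of degree $b_0=d-s-j$ in $w_0,w_1$. Evaluation $\mathcal R\to\O(b_0)|_{d'\Delta}$ is surjective. Filter its kernel by divisibility by powers of $z$. The multiples of $z^{d'}$ form a sum of line bundles of degree $-d'\theta$. For $b<d'$, the $b$-th graded piece is a line bundle of degree
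\[
 (b_0-2b)\theta-(1+\theta)\geq0 .
\]
So this evaluation is $d'\theta$-good.

Tensoring with $\mathcal E/U$ compensates for this loss: the map from $(\mathcal E/U)\otimes\mathcal R$ to $\O(d-s)|_{d'\Delta}$ is $0$-good. The map from $\mathcal E\otimes\mathcal R$ is then $h_1$-good, and
\[
 W_i\otimes\mathcal E\otimes\mathcal R\longrightarrow\mathcal L|_{d'\Delta}
\]
is $(h_1+n^{-2})$-good. By \eqref{good}, so are all the $\varphi_i$.

Since $h_1=O(\nu/n)$, inequality \eqref{main} reads $d'\leq\nu^{O(1)}+3n\nu^{-C_1-4}$. This is false.
\end{proof}

\appendix

\section{Curves with a small Hilbert function}

\emph{We prove \eqref{stA}. Assume that $\dim Z_0\geq2$ and $\Hf(s)<2^s$. We place the curve on a rational variety of small dimension, on which $F$ is nearly generic and jets of low order suffice.}

\subsection{A rational parametrization}
\begin{Statement}\label{graph}
After a linear change of coordinates over $\Q$, there are $r\leq s$, $j<s$, and forms $q,a_0,\dots,a_n$ over $\kk$ in $w=(x_0,\dots,x_r)$, with $\deg q=j$ and $\deg a_i=j+1$, such that
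\[
 q(w)\neq0,\qquad q(w)\,x_i=a_i(w).
\]
\end{Statement}

\begin{proof}
Choose the coordinates one after the other, each general. Let $A^r_j\subset K$ be the $\kk$-span of the monomials of degree $j$ in $x_0,\dots,x_r$.

Suppose that multiplication by $x_r$ were injective from $A^{r-1}_j$ to $K/A^{r-1}_{j+1}$ for all $1\leq r\leq s$ and $j<s$. Then $\dim A^s_s\geq\binom{2s}s\geq2^s$, which is excluded. So for some $r$ and $j$ its kernel contains an element $q\neq0$.

Among the multiplications by linear forms, this one has maximal rank. Every other one therefore maps its kernel into its image. Hence $qx_i\in A^r_{j+1}$ for all $i$.
\end{proof}

Take $a_i=qx_i$ for $i\leq r$. Write $q$ and the other $a_i$ in monomial bases of $A^r_j$ and $A^r_{j+1}$. Their coefficients then lie in an algebraically closed field $\kk_1\subset\kk$ of transcendence degree at most $n\Hf(j+1)$.

Let $\mathcal S\subset S_d$ be the closure of $F$ over $\kk_1$. Its tangent space $S'$ at $F$ has codimension at most $n\Hf(j+1)$. Let $Z'\subset\P^n$ be the closure of the image of $w\mapsto x(w)=a(w)/q(w)$. It has dimension $r\geq2$ and degree at most $(j+1)^r$.

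\subsection{Available variations of the equation}
\begin{Statement}\label{growth}
For all $i,l\geq1$, one has $\Hf(li)\geq l^2\,\Hf(i)/18$.
\end{Statement}

\begin{proof}
Take the lexicographic valuation at a smooth point of $Z_0$, with affine linear functions as local coordinates. The forms of degree $i$ take a set $\Omega$ of $\Hf(i)$ values. Its projection to the first two coordinates is not contained in a line.

Choose $p_0,p_1,p_2\in\Omega$ whose projections span a triangle of maximal area. In the affine frame they define, the projection of $\Omega$ lies in $[-1,1]^2$. So the sets
\[
 \Omega+(l-1-3b_1-3b_2)p_0+3b_1p_1+3b_2p_2\qquad(3b_1+3b_2\leq l-1)
\]
are disjoint. They consist of values of forms of degree $li$.
\end{proof}

Put $b=n^4$ and $\delta=\lceil\log b\rceil$. In this appendix, $k$ is the least order allowed by \eqref{exist} for $N=r$, so that $k=\nu^{O(1)}$. Put $\mu=\lfloor n^{3/4}\rfloor$, and write $d=\mu'+M\mu+k$ with $\mu\leq\mu'<2\mu$.

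Fix a model $Y$ adapted to the $k$-jet of $x$. Choose general linear forms $u,v,\ell_0,\dots,\ell_r$ over $\Q$. Then $u(x)$ and $v(x)$ have no common zero at any place, $uDv-vDu\neq0$, and the $\ell_i$ have no common zero on $Z'$.

We look for a form $Q$ of degree $\mu'$, over $\kk_2=\overline{\kk_1(F)}$, such that $S'$ contains
\begin{equation}\label{blocks}
 Q\,\ell_i^{\,d-\mu'}\quad(0\leq i\leq r),\qquad
 Q\,u^{i\mu+l}\,v^{(M-i)\mu+k-l}\quad(0\leq i\leq M,\ 0\leq l\leq k).
\end{equation}
This imposes at most $n^{5/4}\nu^{O(1)}\Hf(j+1)$ linear conditions on $Q$. By \eqref{growth}, $\Hf(\mu')$ is at least $n^{3/2}\nu^{-O(1)}\Hf(j+1)$, which is larger. Hence there is a solution with $Q(x)\neq0$.

\subsection{A jet differential on $Z'$}
Let $\phi(w)=F(x(w))$. The derivations $q^2\partial/\partial w_i$ preserve the polynomials in $x(w)$. Hence $q^{2|\beta|}\partial^\beta\phi$ is a form on $Z'$ for each multi-index $\beta$. In particular so are $\phi_i=q^2\partial\phi/\partial w_i$.

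Take a resolution $X\to Z'$ over $\kk_2$ on which the $\phi_i$ generate the ideal of a divisor $J$. By Euler's relation they do not all vanish at $[x]$, so the resolution can be taken to be an isomorphism near that point.

\begin{Statement}\label{bertini}
One has $J\leq\operatorname{div}(q^2Q)$.
\end{Statement}

\begin{proof}
This is an instance of Teissier's idealistic Bertini theorem. Each element of $S'$ is $\partial F$ for a derivation $\partial$ of $\kk_2$ over $\kk_1$. At a prime divisor of $X$, extend $\partial$ to the local ring so that it kills a uniformizer, and scale $x$ to be primitive. Then $\partial(F(x))$ is divisible by $F(x)$, and
\[
 q^2\,\partial(F(x))=q^2\,(\partial F)(x)+\sum_i\phi_i\,\partial w_i .
\]
By Euler's relation, $q^2F$ lies in the ideal of the $\phi_i$. Hence so does $q^2(\partial F)(x)$. Now take $\partial F=Q\ell_i^{d-\mu'}$, with $\ell_i$ a unit.
\end{proof}

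Let $E^*$ be the kernel of the surjection $\O(1)^{r+1}\to\O(d+2j)(-J)$ given by the $\phi_i$. Then $E(1)$ is globally generated, and
\[
 \det E=\O(d+2j-r-1)(-J).
\]
Put $g=q^4Q$, of degree $\mu''\leq3\mu$. Consider jets $w(t)=w+\sum_{l=1}^kw^{[l]}t^l$, in the variables $y_l=g^{l-1}w^{[l]}$. The coefficient of $t^l$ in $\phi(w(t))$, multiplied by $q^2g^{l-1}$, is
\[
 \sum_i\phi_i\,y_{l,i}+\sum_{|\beta|\geq2}(q^2Q)^{|\beta|-1}\,\bigl(q^{2|\beta|}\partial^\beta\phi\bigr)\,\Pi_{l,\beta}(y_1,\dots,y_{l-1}),
\]
where the $\Pi_{l,\beta}$ are polynomials of weight $l$ with constant coefficients.

By \eqref{bertini}, these expressions can be divided by a local equation of $J$. They then define an iterated affine bundle over $X$, which is closed in the vector bundle of the variables $y_l$. Its functions of weight $m$, twisted by $\O(m\mu'')$, form a jet algebra modelled on $E(\mu'')$.

Apply \eqref{exist} to this algebra, with $A=\O(1)$, at the jet $\gamma$ of our curve. Multiply the resulting section by $(q^2Q)^\lambda$ to remove the twist by $J$. We obtain a function $P$ on the affine bundle, of multiplicity at most $3r\lambda$ at $\gamma$, with values in $\O(-p)$, where
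\begin{equation}\label{twist}
 p\geq\lambda\bigl(d-\nu^{O(1)}\mu\bigr).
\end{equation}
Since $F$ is generic in $\mathcal S$, the construction spreads out over an \'etale neighbourhood of $F$ in $\mathcal S$.

\subsection{The contradiction}
Deform $F$ in $\mathcal S$, together with the jet $w(t)$, keeping $\phi(w(t))$ fixed modulo $t^{k+1}$. Let $\Xi$ be the divisor of $q(w)\,Q(x)\,(uDv-vDu)$ on $Y$. It has degree at most $3\mu$.

Allow only variations of $w(t)$ that vanish along $(k+1)\Xi$. At each place they are divisible by $q(w(t))$ modulo $t^{k+1}$. So $x(w(t))$ remains integral, and our equations are power series with integral coefficients. Their differential is a morphism
\[
 \psi\colon\ \O(1)^{(r+1)(k+1)}\bigl(-(k+1)\Xi\bigr)\oplus S'\longrightarrow\O(d)[t]/(t^{k+1}).
\]
On the span of the second family in \eqref{blocks}, $\psi$ is the composite of three maps:
\begin{itemize}
\item $M+1$ copies of the map sending a form of degree $k$ in $u,v$ to its $k$-jet, whose determinant is a nonzero constant times $(uDv-vDu)^{k(k+1)/2}$;
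\item the surjection given by the $u(t)^{i\mu}v(t)^{(M-i)\mu}$, whose kernel is a sum of copies of $\O(k-\mu)$;
\item multiplication by $Q(x(t))$.
\end{itemize}
The cokernel of this composite is killed by $\Xi'=(k+1)^2\Xi$, and its kernel satisfies $\mm\geq-\nu^{O(1)}\mu$. As in \eqref{good}(b), after twisting by $-\Xi'$, we obtain $\mm(\ker\psi)\geq-\nu^{O(1)}\mu$.

At a place, put $\psi$ in diagonal form. Multiply all variables by a local equation of $\Xi'$, and divide each equation by its linear coefficient. The equations stay integral and become smooth, with tangent bundle
\[
 \T=(\ker\psi)(-\Xi').
\]
Let $R$ be the resulting ring of formal power series. Over any valuation ring dominating $R$, the point $[x]$ lifts to the family of resolutions, by properness, and the $y_l$ are integral. Thus $P$ is integral there. Since $R$ is normal, $P$ lies in $R$.

Now \eqref{lead} gives $p\leq3r\lambda\,\nu^{O(1)}\mu$. With \eqref{twist} we obtain $d\leq\nu^{O(1)}n^{3/4}$, which is false. This proves \eqref{stA}.\qed

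\section{Entire curves on a slowly moving curve}

\emph{We prove \eqref{stC}, and we fix the constant $C_1$.}

\subsection{Small quantities}
Put $\varepsilon=d\max(h(g),h(\Psi))$. Call a quantity \emph{small} if it is at most $\nu^{O(1)}\varepsilon$, and write $\lesssim$ for an inequality that holds up to a small quantity. The exponents in this appendix do not depend on $C_1$. We choose $C_1$ so large that all small quantities below are at most $\nu^{-10}$.

We use two elementary estimates. By Cramer's rule, a linear system of size $\nu^{O(1)}$ and small height has a basis of solutions of small height. By resultants, if two plane curves of degrees $e_1,e_2$ and heights $h',h''$ meet properly, their common points have height at most $e_1h''+e_2h'$.

For instance, $\Gamma$ contains the images of the points where general constant lines meet $\{g=0\}$, and these have small height. Since $h(x)=1$, it follows that $\Gamma$ is a curve. If it is a line, it has small height. Note also that $1\lesssim e\,h(w)$.

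For a root of a polynomial over $K$, the ramification term of the covering on which it is defined is at most twice the height of the polynomial. This follows from the first main theorem applied to the discriminant of its minimal polynomial. Hence $\nu^{O(1)}$ roots of polynomials of small height are defined on a covering with small ramification. All functions below are taken on such a covering.

The next statement is Chuang's inequality \cite{Chu}. We recall the proof to show that its error is small in our sense.

\begin{Statement}\label{chuang}
Let $a_1,\dots,a_q$ be distinct functions of small height, with $q\leq\nu^{O(1)}$. If $N(\psi,\infty)$ is small and $h(\psi)\geq\nu^{-3}$, then
\[
 \sum_i m(\psi,a_i)\lesssim h(\psi).
\]
\end{Statement}

\begin{proof}
Let $\mathcal D$ be the monic linear differential operator of least order that kills the $a_i$. Its coefficients are quotients of Wronskians, so they have small height. Moreover $\mathcal D\psi\neq0$, since $h(\psi)$ is not small.

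Up to a small error, $\psi$ is close to only one $a_i$ at a time. Apply the lemma on the logarithmic derivative to $\mathcal D\psi/(\psi-a_i)$ and to $\mathcal D\psi/\psi$. This gives
\[
 \sum_i m(\psi,a_i)\lesssim m(\mathcal D\psi,0)\leq h(\mathcal D\psi)\lesssim m(\psi,\infty)\leq h(\psi).\qedhere
\]
\end{proof}

\subsection{Lines}
Suppose that $\Gamma$ is a line meeting $H$ in three distinct points. These points have small height. Since $F(x)=1$, the curve $[x]$ meets none of them at any point of the covering.

The cross ratio $\psi$ of $[x]$ with the three points therefore has small counting functions at $0$, $1$ and $\infty$, and $h(\psi)\gtrsim1$. Then $m(\psi,0)+m(\psi,1)\gtrsim2h(\psi)$, contrary to \eqref{chuang}.

\subsection{The general case}
Call a smooth point $P$ of $\{g=0\}$ \emph{admissible} if $\Psi(P)\neq0$ and $F(\Psi(P))=0$. Its affine coordinates are roots of resultants of $g$ and $F\circ\Psi$, which have small height.

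The counting function $N(w,P)$ is small. Indeed, at a point of the covering, scale $w$, $P$ and $\Psi$ to be primitive. If the contact of $w$ with $P$ exceeded the order of $\Psi(P)$, then $[x]$ and $[\Psi(P)]\in H$ would agree at that point.

\begin{Statement}\label{prox}
For each admissible $P$ there is a nonconstant rational function $\psi$ on $\{g=0\}$, of degree at most $e^2$ and given by forms of small height, such that
\[
 N(\psi(w),\infty)\lesssim0,\qquad e^{-2}\lesssim h(\psi(w))\lesssim e^2 .
\]
Moreover $m(w,P)\gtrsim e^{-4}$.
\end{Statement}

\begin{proof}
Let $l_0,l_1$ be independent linear forms of small height that vanish at $P$ and are prime to $g$. Since $e^2$ exceeds the arithmetic genus, there is a nonconstant function $\psi$, regular off $P$, with a pole of order at most $e^2$. It can be written
\[
 \psi=A_0/l_0^{e^2}=A_1/l_1^{e^2},
\]
with forms $A_0,A_1$ of degree $e^2$. This is a linear condition on $(A_0,A_1)$ modulo $g$, so we may take a solution of small height.

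The two expressions bound $\log^+|\psi(w)|$ by $e^2$ times the Weil function of $P$ at $w$, up to a small error. Hence $N(\psi(w),\infty)$ is small, and
\[
 h(\psi(w))\lesssim e^2\,m(w,P)\lesssim e^2 .
\]
On the other hand, $w$ lies in the proper intersection of $\{g=0\}$ with $\{A_0=\psi(w)\,l_0^{e^2}\}$. So $e^{-1}\lesssim h(w)\lesssim e\,h(\psi(w))$.
\end{proof}

Suppose that $\Gamma$ meets $H$ in more than $\nu^9$ points. All but $O(e^3)$ of them come from admissible points. Take $\psi$ and $l_0$ attached to one admissible point.

We can then find $q=2e^6$ further admissible points $P_i$, at which $l_0$ does not vanish and the values $a_i=\psi(P_i)$ are distinct. These values have small height. The formula $\psi=A_0/l_0^{e^2}$ gives $m(\psi(w),a_i)\gtrsim m(w,P_i)$. By \eqref{prox} and \eqref{chuang},
\[
 2e^2=q\,e^{-4}\lesssim\sum_i m(\psi(w),a_i)\lesssim h(\psi(w))\lesssim e^2 .
\]
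This contradiction proves \eqref{stC}.\qed

\begin{thebibliography}{99}
\bibitem{BH} I. Ben Yaacov and E. Hrushovski, \emph{Globally valued function fields: existential closure}, preprint, 2022.
\bibitem{BK} G. B\'erczi and F. Kirwan, \emph{Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. \textbf{235} (2024).
\bibitem{BD} D. Brotbek and Y. Deng, \emph{Kobayashi hyperbolicity of the complements of general hypersurfaces of high degree}, Geom. Funct. Anal. \textbf{29} (2019).
\bibitem{Cad} B. Cadorel, \emph{Hyperbolicity of generic hypersurfaces of polynomial degree via Green--Griffiths jet differentials}, preprint, 2024.
\bibitem{Chu} C.-T. Chuang, \emph{Une g\'en\'eralisation d'une in\'egalit\'e de Nevanlinna}, Sci. Sinica \textbf{13} (1964).
\bibitem{Dar} L. Darondeau, \emph{Effective algebraic degeneracy of entire curves in complements of smooth projective hypersurfaces}, preprint, 2014.
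\bibitem{Dem} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011).
\bibitem{DMR} S. Diverio, J. Merker and E. Rousseau, \emph{Effective algebraic degeneracy}, Invent. Math. \textbf{180} (2010).
\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994).
\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem{GHX1} B. Guo, L. Hou and S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.
\bibitem{GHX2} B. Guo, L. Hou and S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.
\bibitem{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES \textbf{87} (1998).
\bibitem{MT} J. Merker and T.-A. Ta, \emph{Degrees $d\geq(\sqrt n\log n)^n$ and $d\geq(n\log n)^n$ in the conjectures of Green--Griffiths and of Kobayashi}, arXiv:1901.04042.
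\bibitem{NW} J. Noguchi and J. Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.
\bibitem{PR} G. Pacienza and E. Rousseau, \emph{On the logarithmic Kobayashi conjecture}, J. Reine Angew. Math. \textbf{611} (2007).
\bibitem{RY} E. Riedl and D. Yang, \emph{Applications of a Grassmannian technique to hyperbolicity, Chow equivalency, and Seshadri constants}, J. Algebraic Geom. \textbf{31} (2022).
\bibitem{Siu} Y.-T. Siu, \emph{Hyperbolicity of generic high-degree hypersurfaces in complex projective space}, Invent. Math. \textbf{202} (2015).
\end{thebibliography}

\end{document}
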